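\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\Hom}{\mathrm{Hom}}
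\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Vect}{\mathrm{Vect}_\Bbbk}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\NCob}{\mathbf{NCob}}
\newcommand{\ACob}{\mathbf{ACob}}
\newcommand{\FCat}{\mathbf{FCat}_\Bbbk}
\newcommand{\PrL}{\mathbf{Pr}_\Bbbk}
\newcommand{\Bal}{\mathbf{Bal}}
\newcommand{\Fam}{\mathbf{Fam}}
\newcommand{\ETQFT}{\mathbf{ETQFT}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\hatA}{\boldsymbol{\hat{A}}_\calE}
\newcommand{\bcs}{\mathbin{\natural}}

\begin{document}

\title{On the Classification of Non-Semisimple Extended TQFTs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Renzi associates with every (not necessarily semisimple) modular category a $3$-dimensional ETQFT containing both the Kerler--Lyubashenko TQFT and its renormalized version. We prove that, on non-compact cobordisms, these theories and their direct sums are the only ETQFTs. More precisely, the $2$-groupoid of non-compact ETQFTs with values in finitely complete linear categories and with a given anomaly is equivalent to the $2$-groupoid of finite families of modular categories with matching anomaly. For locally presentable linear categories, the same holds with arbitrary families. The circle category is not assumed to be abelian, finite, or rigid, and no presentation of the cobordism $2$-category is used.
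\end{abstract}

\maketitle

\section{Introduction}

A $3$-dimensional ETQFT (Extended Topological Quantum Field Theory) assigns categories to closed curves, functors to surfaces, and natural transformations to $3$-manifolds with corners. When all $3$-manifolds are allowed, these theories are classified by semisimple modular categories. This is the outcome of the program of Bartlett, Douglas, Schommer-Pries, and Vicary \cite{BDSV15}, and Lim \cite[Theorems~C \& D]{Li26} has recently given a proof that avoids its Cerf-theoretic part.

Non-semisimple modular categories appear once some $3$-manifolds are excluded. For a modular category $\calC$ with adjoint end $\calE$, De Renzi \cite{D26} constructs an ETQFT
\[
 \hatA : \ACob_\calC \to \FCat
\]
from admissible $\calC$-decorated cobordisms to finitely complete linear categories. His main theorem states that the circle category of $\hatA$ is $\calC$, and that $\hatA$ restricts both to the Kerler--Lyubashenko TQFT \cite{KL01} and to its renormalized version \cite{DGGPR19}. The undecorated part of $\ACob_\calC$ does not depend on $\calC$. It is the $2$-category $\NCob$ of \textit{non-compact} cobordisms, in which every component of every $3$-manifold meets the outgoing boundary.

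In this paper, we strengthen this existence theorem to a classification. By an \textit{ETQFT with target $\bfX$} we mean, from now on, a symmetric monoidal $2$-functor $Z : \NCob \to \bfX$. Its \textit{anomaly} is its value on the empty $3$-manifold with signature $1$. ETQFTs with anomaly $\zeta$, symmetric monoidal equivalences, and invertible monoidal modifications form a $2$-groupoid $\ETQFT_\zeta(\bfX)$. Besides $\FCat$, we consider the larger target $\PrL^\co$ of locally presentable linear categories, whose $2$-morphisms are reversed so that it contains $\FCat$.

Every modular category has an invariant $\xi(\calC) \in \Bbbk^\times$, which in the semisimple case is the ratio of its two Gauss sums. Let $\Fam_\zeta$ be the $2$-groupoid of families $(\calC_i)_{i \in I}$ of modular categories with $\xi(\calC_i) = \zeta^2$, indexed by arbitrary sets. Its $1$-morphisms are bijections of index sets together with ribbon equivalences, and its $2$-morphisms are monoidal natural isomorphisms. Let $\Fam_\zeta^{\mathrm{fin}}$ be the full sub-$2$-groupoid of finite families.

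\begin{introthm}\label{T:A}
 Let $\Bbbk$ be an algebraically closed field and let $\zeta \in \Bbbk^\times$. Evaluation on the circle induces equivalences of $2$-groupoids
 \[
  \ETQFT_\zeta(\FCat) \simeq \Fam_\zeta^{\mathrm{fin}}, \qquad
  \ETQFT_\zeta(\PrL^\co) \simeq \Fam_\zeta.
 \]
 The ETQFT corresponding to a family is the direct sum of the restrictions to $\NCob$ of the theories $\hatA$ with anomaly $\zeta$ associated with its members.
\end{introthm}

In particular, every ETQFT whose state space on $S^2$ is $1$-dimensional is one of De Renzi's theories, for a unique modular category, and its symmetries are exactly the ribbon autoequivalences of that category (Corollary~\ref{C:simple}). The uniqueness part of Theorem~\ref{T:A} holds for every target.

\begin{introthm}\label{T:B}
 Let $\bfX$ be a symmetric monoidal $2$-category, and let $Z,Z' : \NCob \to \bfX$ be ETQFTs with the same anomaly. Evaluation on the circle is an equivalence from the groupoid of equivalences $Z \simeq Z'$ to the groupoid of twist-preserving braided monoidal equivalences $Z(S^1) \simeq Z'(S^1)$.
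\end{introthm}

The classification of non-compact ETQFTs was posed as a problem by Lagiotis \cite[Section~1.3]{L25}, who expected the circle category to be some generalization of a modular category, with rigidity imposed only on projective objects. Theorem~\ref{T:A} shows that nothing beyond direct sums occurs. Lagiotis also constructs a representation with circle category $\calC$ of a conjectural presentation of $\NCob$, and \cite{D26} conjectures that it is equivalent to $\hatA$. We do not prove that presentation. However, Theorem~\ref{T:B} gives the conjectured equivalence, for matching conventions and anomaly, as soon as his representation descends to $\NCob$.

Several earlier ideas enter our proofs. That uniqueness needs only generators, once existence is known by a direct construction, is the strategy of \cite{Li26} in the semisimple case. Theorem~\ref{T:B} is a $3$-dimensional counterpart of the results of Andersen and Ueno \cite{AU12} and of Brochier and Woike \cite{BW22}, which recover modular functors from genus zero. Its last step uses the principle of Ha\"ioun \cite{H24} that each handle determines the next one. The topological source of duals and twists is the one found in \cite{BDSV15}. That dualizable linear categories are abelian is a theorem of Stefanich \cite{St23}.

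\subsection{Structure of the paper}

Section~\ref{S:algebra} introduces our targets and states a finiteness criterion, which is proved in Appendix~\ref{A:finite}. Section~\ref{S:topology} shows that all of $\NCob$ can be recovered from a short list of planar $2$-morphisms, two adjunctions, and the anomaly. Section~\ref{S:ETQFT} proves Theorem~\ref{T:B} and realizes every family of modular categories. Section~\ref{S:circle} determines the circle category of an arbitrary ETQFT and completes the proof of Theorem~\ref{T:A}.

\section{Algebraic preliminaries}\label{S:algebra}

In this section, we describe the targets and the algebraic structures to be classified. The field $\Bbbk$ is algebraically closed, of any characteristic, and $2$-categories and $2$-functors are weak unless stated otherwise. As in \cite{D26}, we write $\circ$ and $\ast$ for horizontal and vertical composition, and $\triangleright$ and $\triangleleft$ for whiskering.

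\subsection{Finitely complete and locally presentable linear categories}

Let $\FCat$ be the $2$-category of small finitely complete linear categories and left exact linear functors, and let $\PrL$ be the $2$-category of locally presentable linear categories and cocontinuous linear functors. Both are symmetric monoidal for Kelly's tensor product $\boxtimes$, see \cite[Section~2.2]{D26} and \cite[Section~2]{BCJ15}. The assignment
\[
 \calC \mapsto \tilde{\calC} := \Ind(\calC^\op)
\]
identifies $\FCat$ with the symmetric monoidal sub-$2$-category of $\PrL^\co$ formed by locally finitely presentable categories, functors preserving compact objects, and all natural transformations.

Direct sums in $\PrL$ are given by products of categories, and $\boxtimes$ distributes over them. If $L$ has a fully faithful right adjoint, then so does $L \boxtimes \id$. For categories of right modules, we have $\Mod_R \boxtimes \Mod_{R'} \simeq \Mod_{R \otimes R'}$. An object of a Grothendieck category is \textit{finitely generated} if it is not a directed union of proper subobjects.

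\begin{proposition}\label{P:finite}
 Let $\calD$ be a dualizable object of $\PrL$, with coevaluation object $\Delta \in \calD \boxtimes \calD^\vee$.
 \begin{enumerate}
  \item $\calD$ is a Grothendieck abelian category, and $\boxtimes : \calD \times \calD \to \calD \boxtimes \calD$ is exact in each variable.
  \item If $\Delta$ is finitely generated, and if the functor $V \mapsto V \otimes \Delta$ on $\Vect$ preserves products, then $\calD \simeq \Mod_B$ for a finite-dimensional algebra $B$.
 \end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{A:finite}.

\subsection{Balanced algebras and modular categories}\label{S:modular}

A \textit{balanced algebra} in a symmetric monoidal $2$-category $\bfX$ is a braided pseudomonoid equipped with a twist. Balanced algebras, twist-preserving braided monoidal equivalences, and invertible monoidal $2$-morphisms form a $2$-groupoid $\Bal(\bfX)$. For our two targets, these are balanced monoidal categories whose tensor product is left exact, respectively cocontinuous, in each variable. Here and below, we transfer balanced structures across $\op$ and $\co$ by inverting the constraints.

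A \textit{modular category} is a finite ribbon category $\calC$ with simple unit whose transparent objects are direct sums of copies of $\one$. Its adjoint end carries a normalized integral form $\lambda$, which is unique up to sign \cite[Section~4.1]{D26}. Let $\zeta_\lambda \in \Bbbk^\times$ be the corresponding value of the $+1$-framed red unknot, that is, the scalar contributed by an isolated $+1$-framed surgery component \cite[Sections~4.2 \& 4.3]{D26}. We have $\zeta_{-\lambda} = -\zeta_\lambda$, so
\[
 \xi(\calC) := \zeta_\lambda^2
\]
depends only on $\calC$, and choosing $\lambda$ amounts to choosing a square root of $\xi(\calC)$.

\begin{remark}\label{R:fam}
 The $2$-functor $\Fam_\zeta \to \Bal(\PrL^\co)$ sending $(\calC_i)_{i \in I}$ to $\calD = \bigoplus_i \tilde{\calC}_i$ is an equivalence on morphism groupoids. Indeed, the units $\one_i$ of the summands are exactly the simple subobjects of $\one$, and $\calC_i^\op$ is the category of compact objects of $\one_i \otimes \calD$. Since equivalences preserve compact objects, $\Bal(\FCat) \to \Bal(\PrL^\co)$ is an equivalence on morphism groupoids too.
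\end{remark}

\section{Topological preliminaries}\label{S:topology}

In this section, we collect the topological input of the classification. All manifolds are compact and oriented.

\subsection{Non-compact cobordisms}\label{S:NCob}

We use the symmetric monoidal $2$-category $\Cob$ of \cite[Section~3.2]{D26}. Its objects are closed $1$-manifolds. Its $1$-morphisms are cobordisms $\Sigma$ equipped with a Lagrangian subgroup of $H_1(\Sigma)$. Its $2$-morphisms are classes of $3$-dimensional cobordisms with corners, called \textit{supports}, equipped with an integer, called the \textit{signature}. Signatures add under horizontal composition and disjoint union. Under vertical composition, their sum is corrected by the Maslov index of three Lagrangians of the middle surface: the one pushed forward from the source, its own, and the one pulled back from the target. The sub-$2$-category $\NCob$ retains the $2$-morphisms all of whose components meet the outgoing horizontal boundary.

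Let $\sigma : \id_\varnothing \Rightarrow \id_\varnothing$ be the empty $2$-morphism with signature $1$. We call a $2$-morphism a \textit{mapping cylinder}, or a \textit{$k$-handle attachment}, if its support is one, whatever its signature and Lagrangians. Mapping cylinders are invertible. We write $\id_n$ for the identity of a union of $n$ standard circles.

Let $D : \varnothing \to S^1$ be the disc, and let $P : S^1 \sqcup S^1 \to S^1$ be the disc with two holes. They make $S^1$ into a balanced algebra, whose associator $\alpha$, unitors $l$ and $r$, braiding $\beta$, and twist $\theta$ are the usual mapping cylinders, with signature $0$. We fix handedness by asking that the holes trace a positive crossing under $\beta$ and a positive full twist under $\theta$. Consequently, $Z(S^1)$ is a balanced algebra for every ETQFT $Z$.

Let $\Sigma^\dagger$ be obtained from $\Sigma$ by reversing the orientation and exchanging source and target. In $\Cob$, there is an adjunction $\Sigma \dashv \Sigma^\dagger$ whose unit $\eta_\Sigma$ and counit $\varepsilon_\Sigma$ are supported on $\Sigma \times [0,1]$, and the mate of a $2$-morphism has the same underlying $3$-manifold \cite[Appendix~B]{D26}. The following three adjunctions lie in $\NCob$:
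\begin{align*}
 D &\dashv D^\dagger, & \eta_D &: \id_\varnothing \Rightarrow D^\dagger \circ D, & \varepsilon_D &: D \circ D^\dagger \Rightarrow \id_1, \\
 P &\dashv P^\dagger, & \eta_P &: \id_2 \Rightarrow P^\dagger \circ P, & \varepsilon_P &: P \circ P^\dagger \Rightarrow \id_1, \\
 P^\dagger &\dashv P, & \eta_{P^\dagger} &: \id_1 \Rightarrow P \circ P^\dagger, & \varepsilon_{P^\dagger} &: P^\dagger \circ P \Rightarrow \id_2.
\end{align*}
In the first line, the unit and counit are handle attachments of index $0$ and $1$. In the other two, they have index $1$ and $2$. Let $s \subset P$ be the segment joining the two holes, and let $s' \subset P$ be the diameter separating them. The double of $s$ in $P \circ P^\dagger$ is the attaching circle of $\varepsilon_P$ and the belt circle of $\eta_{P^\dagger}$. The double of $s'$ in $P^\dagger \circ P$ is the belt circle of $\eta_P$ and the attaching circle of $\varepsilon_{P^\dagger}$.

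The next lemma is the geometric content of the rigidity relations of \cite{BDSV15}.

\begin{lemma}\label{L:Frobenius}
 Choose either adjunction between $P$ and $P^\dagger$. Pasting $\alpha^{\pm 1}$ with one unit and one counit yields a $2$-morphism between $P^\dagger \circ P$ and $(\id_1 \sqcup P) \circ (P^\dagger \sqcup \id_1)$, and one between $P^\dagger \circ P$ and $(P \sqcup \id_1) \circ (\id_1 \sqcup P^\dagger)$. Both are mapping cylinders.
\end{lemma}

\begin{proof}
 The first $2$-morphism is a $1$-handle attachment followed by a $2$-handle attachment. The intermediate surface is $P^\dagger \circ P_3 \circ (P^\dagger \sqcup \id_1)$, where $P_3$ is a disc with three holes. Consider the belt circle of the $1$-handle and the attaching circle of the $2$-handle. One of them lies in $P^\dagger \circ P_3$, and is the double of an arc separating the first hole from the other two. The other lies in $P_3 \circ (P^\dagger \sqcup \id_1)$, and is the double of the segment joining the first two holes. They meet transversely in a single point, so the handles cancel. The second case is the mirror image of the first.
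\end{proof}

\subsection{The one-holed torus}\label{S:torus}

The category $\NCob(\varnothing,S^1)$ is monoidal, with product $\Sigma \bcs \Sigma' := P \circ (\Sigma \sqcup \Sigma')$ and unit $D$. We suppress its constraints. Consider the annulus $A := P^\dagger \circ D$ and the one-holed torus $T := P \circ A$. Let $a \subset T$ be the core of $A$, which spans the Lagrangian of $T$, and let $b \subset T$ be the double of $s$. We define four morphisms.
\begin{itemize}
 \item $t := P \triangleright (\theta \sqcup \id) \triangleleft A : T \Rightarrow T$ is the Dehn twist along $a$.
 \item $e := \varepsilon_P \triangleleft D : T \Rightarrow D$ is the $2$-handle attachment along $b$.
 \item $\iota := P \triangleright j : D \Rightarrow T$, where $j : D \sqcup D \Rightarrow A$ corresponds to the unitor $D \bcs D \Rightarrow D$ under $P \dashv P^\dagger$. This is a $1$-handle attachment with belt circle $a$.
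 \item $\omega := (e \bcs e) \ast \tau : T \bcs T \Rightarrow D$. Here, we view $T \bcs T$ as a disc with four holes glued to $A \sqcup A$, and $\tau$ is the double braiding of the second and third holes.
\end{itemize}
The morphism $\omega$ is the Hopf pairing of the one-holed torus. Its non-degeneracy is well known, see \cite{K03}, and we include an argument because we need the product structure behind it.

\begin{lemma}\label{L:torus}
 \leavevmode
 \begin{enumerate}
  \item $\omega$ is the evaluation of a self-duality of $T$ in $\NCob(\varnothing,S^1)$.
  \item The transpose $t'$ of $t$, defined by $\omega \ast (t' \bcs \id) = \omega \ast (\id \bcs t)$, is the mapping cylinder of a Dehn twist along a curve $b'$ meeting $a$ exactly once.
  \item There exist integers $q$, $n_+$, and $n_-$, with $|n_+ - n_-| = 2$, such that
  \[
   e \ast t^{q \pm 1} \ast t' \ast \iota = \sigma^{n_\pm} \sqcup \id_D.
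  \]
 \end{enumerate}
\end{lemma}

\begin{proof}
 The support of $e$ is the exterior in $D \times [0,1]$ of an unknotted arc with endpoints on the bottom face and with meridian $a$. Hence, the support of $\omega$ is the exterior of two such arcs whose adjacent legs make one full twist. This is also the exterior in $S^3$ of the graph formed by the two arcs and by the straight segment through their four endpoints. The outer pieces of this segment close the arcs into a Hopf link, and the middle piece is a cocore of a Hopf band spanning it. The exterior of the Hopf link is $S^1 \times S^1 \times [0,1]$, with the band as a vertical annulus. Removing a vertical arc, we find that the support of $\omega$ is a product $T \times [0,1]$ whose two ends are the two copies of $T$.

 Thus, up to mapping classes of these two copies, the support of $\omega$ is obtained by gluing $T \times [0,1]$ to $D \times [0,1]$. The gluing identifies $\gamma \times [0,1]$, for an arc $\gamma \subset \partial T$, with a $\cap$-shaped band in the vertical boundary. Define $\omega' : D \Rightarrow T \bcs T$ in the same way, using a $\cup$-shaped band. In both zig-zag composites of $\omega$ and $\omega'$, a single copy of $T \times [0,1]$ is attached along a band that can be straightened. Both composites are therefore mapping cylinders, hence invertible. Correcting $\omega'$ by the inverse of one of them yields a coevaluation, which proves (i).

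 Let $b'$ be the curve of the first copy of $T$ that is parallel, in the product structure, to the curve $a$ of the second copy. Twisting along the annulus between them shows that $t'$ is a Dehn twist along $b'$, up to signature. The two meridians form a basis of the first homology of the Hopf link exterior. Therefore, $a$ and $b'$ form a basis of $H_1(T)$, and they meet once after an isotopy. This proves (ii).

 It follows that $t' \ast \iota$ is a $1$-handle attachment whose belt circle meets $a$ once. Some power $t^q$ carries this circle to $b$. The two $1$-handle attachments $M_\pm := t^{q \pm 1} \ast t' \ast \iota$ have the same signature, because $t$ has signature $0$ and preserves the Lagrangian. For a suitable orientation of $a$, their belt circles have classes $b \pm a$, and so meet $b$ once. Hence $e \ast M_\pm$ is supported on $D \times [0,1]$. The Maslov corrections in these two compositions are those of the triples of lines $(b+a,a,b)$ and $(b-a,a,b)$ in a symplectic plane. These are triples of distinct lines with opposite cyclic orders, so one index is $1$ and the other is $-1$. This proves (iii).
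\end{proof}

\subsection{Generation}\label{S:generation}

Let $\bfW$ be the symmetric monoidal $2$-category whose objects and $1$-morphisms are freely generated by $S^1$ and by $D$, $P$, $D^\dagger$, $P^\dagger$, and whose $2$-morphisms are all the $2$-morphisms of $\NCob$ between the corresponding surfaces. We call its $1$-morphisms \textit{words}. Every surface decomposes into discs and pairs of pants, and a change of Lagrangian is realized by a mapping cylinder. So $\bfW \to \NCob$ is an equivalence of $2$-categories, and hence of symmetric monoidal $2$-categories, by the Whitehead theorem of \cite{S11}.

\begin{definition}
 A class $\calG$ of $2$-morphisms of $\bfW$ is \textit{saturated} if:
 \begin{itemize}
  \item[(S1)] it contains the identities and the structure $2$-morphisms of the symmetric monoidal $2$-category $\bfW$, and it is closed under $\circ$, $\ast$, $\sqcup$, and inverses;
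  \item[(S2)] whenever it contains the unit of an adjunction, it contains the counit;
  \item[(S3)] whenever it contains the evaluation of a duality in $(\bfW(\varnothing,S^1),\bcs)$, it contains the coevaluation.
 \end{itemize}
\end{definition}

\begin{proposition}\label{P:generation}
 A saturated class $\calG$ containing
 \[
  \sigma, \quad \alpha, \quad l, \quad r, \quad \beta, \quad \theta, \quad \eta_D, \quad \varepsilon_D, \quad \eta_P, \quad \varepsilon_P
 \]
 contains every $2$-morphism of $\bfW$.
\end{proposition}

\begin{proof}
 Since $\sigma^{\pm 1} \in \calG$, we can ignore signatures.

 \textit{Changing words.} We claim that two parallel words whose surfaces are diffeomorphic relative to the boundary are related by some mapping cylinder in $\calG$. Identifying words related by such a cylinder yields a symmetric monoidal category $H$, with a realization functor to the ordinary category $2\mathrm{Cob}$ of $2$-dimensional cobordisms. The class $\calG$ contains $\alpha$, $l$, $r$, $\beta$, their mates for $D \dashv D^\dagger$ and $P \dashv P^\dagger$, and the $2$-morphisms of Lemma~\ref{L:Frobenius} for $P \dashv P^\dagger$. All of these are mapping cylinders, so $S^1$ is a commutative Frobenius algebra in $H$. Now, $2\mathrm{Cob}$ is the free symmetric monoidal category on a commutative Frobenius algebra \cite{K04}. We get a functor $2\mathrm{Cob} \to H$ such that $H \to 2\mathrm{Cob} \to H$ fixes the generators, and is thus isomorphic to the identity. Hence $H \to 2\mathrm{Cob}$ is faithful, which is the claim.

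 \textit{Genus zero and one.} Let $P_n$ be any iterated product of $n$ circles, with $P_0 = D$ and $P_1 = \id_1$. The mapping class group of $P_n$ is the pure framed braid group. Every framed braid is a composite of associators, braidings, twists, and their inverses, so $\calG$ contains all mapping classes of $P_n$. By their definitions, $t$ and $\omega$ belong to $\calG$. By (S3), so does the coevaluation of $\omega$, and hence so does $t'$.

 \textit{Mapping cylinders.} We claim that all mapping cylinders belong to $\calG$. By the first step, it suffices to treat the self-diffeomorphisms of one word for each surface. Permutations of identical closed components are realized by structure $2$-morphisms, so we can assume the surface is connected. If it has genus $g$, with $m$ incoming and $n$ outgoing circles, we choose
 \[
  w = \big( (D^\dagger \circ P_{m+g+n}) \sqcup \id_n \big) \circ \big( \id_m \sqcup T^{\sqcup g} \sqcup A_n \big),
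 \]
 where $A_n$ consists of $n$ nested copies of $A$. Let $a_k$ and $b'_k$ be the curves $a$ and $b'$ in the $k$th copy of $T$.

 The mapping class group of $w$ is generated by the Dehn twists along the curves $b'_k$ and along curves disjoint from $a_1 \cup \dots \cup a_g$. For closed surfaces, this collection contains the Lickorish generators \cite[Section~4.4]{FM12}. Boundary components can then be added one at a time with the Birman exact sequence. Indeed, the subgroup generated by the collection contains the new boundary twist and all pushes along loops missing the curves $a_k$. Conjugating by the twist along $b'_k$, it also contains a push along a loop crossing $a_k$ once and missing the other curves $a_h$. These loops generate the fundamental group.

 The twist along $b'_k$ is obtained from $t'$ by whiskering. After absorbing the pair of pants of each $T = P \circ A$ into $P_{m+g+n}$ by structure $2$-morphisms, every curve disjoint from $a_1 \cup \dots \cup a_g$ can be isotoped into a subword $P_{m+2g+n}$. So the claim follows from the second step.

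 \textit{Handles.} The complement of the attaching region of a handle is represented by a word. Hence, up to mapping cylinders on both sides, every handle attachment of index $0$, $1$, or $2$ is obtained by whiskering and disjoint union with identities from
 \[
  \eta_D, \qquad \varepsilon_D, \qquad \text{or} \qquad \eta_{D^\dagger} : \id_1 \Rightarrow D \circ D^\dagger,
 \]
 respectively. Thus $\calG$ contains all handle attachments of index $0$ and $1$, and in particular $\eta_{P^\dagger}$. By (S2), it contains $\varepsilon_{P^\dagger}$. Up to mapping cylinders, $\eta_{D^\dagger}$ equals
 \[
  (D^\dagger \sqcup \id_1) \triangleright \varepsilon_{P^\dagger} \triangleleft (\id_1 \sqcup D),
 \]
 so $\calG$ contains all handle attachments of index $2$. Finally, a cobordism all of whose components meet the outgoing horizontal boundary has a handle decomposition without $3$-handles, see \cite{H24} for the setting with corners.
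\end{proof}

\section{Extended TQFTs}\label{S:ETQFT}

In this section, we show that an ETQFT is determined by its balanced algebra and its anomaly, and that every object of $\Fam_\zeta$ comes from an ETQFT.

\subsection{Uniqueness}

The symmetric monoidal $2$-category $\bfW$ has a tautological presentation, with one generating object, four generating $1$-morphisms, all of its $2$-morphisms as generators, and all identities between them as relations. The cofibrancy theorem \cite[Theorem~2.78]{S11} therefore allows us to compute the $2$-groupoid of ETQFTs, up to equivalence, as follows.
\begin{itemize}
 \item Objects are strict symmetric monoidal $2$-functors $Z : \bfW \to \bfX$.
 \item A $1$-morphism $Z \to Z'$ consists of an equivalence $\varphi : Z(S^1) \to Z'(S^1)$ and, for each of the four generators $\Sigma$, with $m$ incoming and $n$ outgoing circles, of an invertible $2$-morphism
 \[
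  \varphi_\Sigma : Z'(\Sigma) \circ \varphi^{\otimes m} \Rightarrow \varphi^{\otimes n} \circ Z(\Sigma).
 \]
 By pasting, these determine $\varphi_w$ for every word $w$, and the family $\varphi_w$ is required to be natural with respect to all $2$-morphisms of $\bfW$.
 \item A $2$-morphism is an invertible $2$-morphism $\varphi \Rightarrow \psi$ of $\bfX$ that is compatible with $\varphi_\Sigma$ and $\psi_\Sigma$ for the four generators.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{T:B}]
 Let $(\varphi,\varphi_D,\varphi_P)$ be an equivalence of balanced algebras. For $\Sigma \in \{ D,P \}$, the $1$-morphisms $Z(\Sigma^\dagger)$ and $Z'(\Sigma^\dagger)$ are right adjoint to $Z(\Sigma)$ and $Z'(\Sigma)$. By uniqueness of adjoints, there is exactly one invertible $\varphi_{\Sigma^\dagger}$ for which naturality holds with respect to $\eta_\Sigma$ and $\varepsilon_\Sigma$, namely the inverse of the mate of $\varphi_\Sigma$. Taking mates is compatible with pasting. So every invertible monoidal $2$-morphism $\varphi \Rightarrow \psi$ is also compatible with $\varphi_{\Sigma^\dagger}$ and $\psi_{\Sigma^\dagger}$. This proves that evaluation on the circle is fully faithful.

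 For essential surjectivity, let $\calG$ be the class of $2$-morphisms with respect to which the family $\varphi_w$ is natural. It contains the ten $2$-morphisms of Proposition~\ref{P:generation}: the first because the anomalies agree, the next five because $\varphi$ is an equivalence of balanced algebras, and the last four by construction.

 Transporting $Z'$ along $\varphi$ and the four $2$-morphisms $\varphi_\Sigma$ yields a strict symmetric monoidal $2$-functor $Z''$ that agrees with $Z$ on objects and words, and
 \[
  \calG = \{ M \mid Z(M) = Z''(M) \}.
 \]
 This makes (S1) clear. Condition (S2) holds because the unit of an adjunction between two given $1$-morphisms determines the counit. Since $Z$ and $Z''$ agree on $\alpha$, $l$, and $r$, they induce monoidal functors from $\bfW(\varnothing,S^1)$ to the same monoidal category $\bfX(\one,Z(S^1))$, with the same values on objects and the same constraints. Then (S3) holds because an evaluation determines its coevaluation. By Proposition~\ref{P:generation}, the family $\varphi_w$ is natural with respect to every $2$-morphism.
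\end{proof}

\subsection{ETQFTs from modular categories}

Let $\calC$ be a modular category with a normalized integral form $\lambda$, and let $Z_{\calC,\lambda} : \NCob \to \FCat$ be the restriction of the symmetric monoidal $2$-functor $\hatA$ of \cite{D26}.

\begin{proposition}\label{P:existence}
 The ETQFT $Z_{\calC,\lambda}$ has anomaly $\zeta_\lambda$, and $Z_{\calC,\lambda}(S^1) \simeq \calC$ as a balanced algebra.
\end{proposition}

\begin{proof}
 The theory $\hatA$ is obtained by a universal construction from an invariant of closed decorated $3$-manifolds, which in signature $n$ is computed from a surgery link of signature $n$ \cite[Section~4.3]{D26}. Adding a distant $+1$-framed unknot raises $n$ by one and multiplies the invariant by $\zeta_\lambda$. This gives the anomaly.

 Before finite completion, the category attached to a closed $1$-manifold $\Gamma$ is a quotient of the linear span of $\ACob_\calC(\varnothing,\Gamma)$ in which skein relations hold. Cobordisms act by gluing, and the monoidal structure is given by disjoint union \cite[Sections~5.1 \& 5.2]{D26}. By \cite[Section~5.5]{D26}, sending $X \in \calC$ to the disc $D_X$ with one point labeled by $X$ is an equivalence onto the circle category, which is thus unchanged by finite completion.

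 The cylinder containing a coupon labeled by $\id_{X \otimes Y}$ is a natural isomorphism $D_X \bcs D_Y \cong D_{X \otimes Y}$, and similarly $D \cong D_{\one}$. When their holes are filled with marked discs, the mapping cylinders $\alpha$, $l$, $r$, $\beta$, and $\theta$ become copies of $D \times [0,1]$ containing the framed braids traced by the holes. These are trivial braids for $\alpha$, $l$, and $r$, a positive crossing for $\beta$, and a positive twist for $\theta$. By the skein relations, $X \mapsto D_X$ is a twist-preserving braided monoidal functor.
\end{proof}

\subsection{Direct sums}

Finite direct sums of TQFTs are standard. Non-compactness allows infinite ones too.

\begin{proposition}\label{P:sum}
 For every family $(Z_i)_{i \in I}$ in $\ETQFT_\zeta(\PrL^\co)$, there exists $Z \in \ETQFT_\zeta(\PrL^\co)$ with $Z(S^1) \simeq \bigoplus_i Z_i(S^1)$ as a balanced algebra. If $I$ is finite and every $Z_i$ takes values in $\FCat$, then so does $Z$.
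\end{proposition}

\begin{proof}
 We replace $\NCob$ by the equivalent sub-$2$-category of surfaces whose Lagrangian is a direct sum over connected components. A \textit{coloring} of a manifold $N$ is a locally constant map $\chi : N \to I$. Almost all of its fibers $N_i$ are empty, so we can define $Z(N,\chi)$ as the box tensor product of the values $Z_i(N_i)$. When $N$ is a $2$-morphism of signature $n$, we give each $N_i$ signature $0$ and multiply the result by $\zeta^n$. Since the Maslov index is additive and all the anomalies equal $\zeta$, this defines a symmetric monoidal $2$-functor on colored cobordisms.

 For an object $\Gamma$, a $1$-morphism $\Sigma$, and a $2$-morphism $M : \Sigma \Rightarrow \Sigma'$, we now set
 \[
  Z(\Gamma) := \bigoplus_\chi Z(\Gamma,\chi), \qquad Z(\Sigma) := \bigoplus_\chi Z(\Sigma,\chi), \qquad Z(M) := \sum_\chi Z(M,\chi),
 \]
 where each term acts between the summands determined by the restrictions of $\chi$ to the boundary. As a natural transformation, $Z(M)$ goes from $Z(\Sigma')$ to $Z(\Sigma)$. By non-compactness, a coloring of $\Sigma'$ extends to at most one coloring of $M$. So the last sum has at most one term on each summand of its source, and it is well defined.

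 A coloring of a glued manifold is a pair of colorings that agree on the common part, and a coloring of a disjoint union is a pair of colorings. Composition and $\boxtimes$ distribute over direct sums. Therefore, $Z$ inherits its coherence data and axioms, one coloring at a time, from the colored theory. The colorings of $D$ and $P$ are constant, which gives the balanced algebra. If $I$ is finite, then all the sums are finite, which gives the last assertion.
\end{proof}

\section{Identification of the circle category}\label{S:circle}

In this section, we prove the converse of Propositions~\ref{P:existence} and \ref{P:sum}. Let $Z \in \ETQFT_\zeta(\PrL^\co)$, and set
\[
 \calD := Z(S^1), \quad u := Z(D), \quad c := Z(D^\dagger), \quad m := Z(P), \quad \delta := Z(P^\dagger).
\]
Thus $u(V) = V \otimes \one$ and $m(X \boxtimes Y) = X \otimes Y$. Let $\Delta := \delta(\one)$. Keeping in mind that $Z$ reverses $2$-morphisms, we have the following properties in $\PrL$.
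\begin{itemize}
 \item[(a)] There are adjunctions $c \dashv u$ and $\delta \dashv m \dashv \delta$. In particular, $\calD(X,\one) \cong c(X)^*$.
 \item[(b)] The functors $c \circ m$ and $\delta \circ u$ exhibit $\calD$ as its own dual, because the zig-zag composites of the two annuli are cylinders.
 \item[(c)] The adjunction $m \dashv \delta$ is an adjunction of right $\calD$-module functors, because the canonical lax module structure on $\delta$ is invertible, by Lemma~\ref{L:Frobenius}.
 \item[(d)] We have $f \circ (\theta_X \otimes \id_Y) = f \circ (\id_X \otimes \theta_Y)$ for every $f : X \otimes Y \to \one$. This follows from (a), because the two boundary twists of the annulus $D^\dagger \circ P$ are isotopic.
\end{itemize}
By (b) and Proposition~\ref{P:finite}, both $\calD$ and $\calD \boxtimes \calD$ are Grothendieck categories. By (a), $m$ is exact, so $\otimes$ is exact in each variable.

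\subsection{Decomposition of the unit}

The next proof begins like that of \cite[Proposition~1.17]{DM82}, but it uses (b) in place of rigidity.

\begin{lemma}\label{L:unit}
 There is a decomposition $\calD \simeq \bigoplus_{i \in I} \calD_i$ of balanced algebras in which each $\calD_i$ has a simple unit and satisfies \textup{(a)--(d)}. Moreover, $\dim Z(S^2) = |I|$.
\end{lemma}

\begin{proof}
 Let $U \subset \one$ be a subobject. The zero morphism $U \to \one \to \one/U$ factors as an epimorphism $U \otimes \one \to U \otimes (\one/U)$ followed by a monomorphism $U \otimes (\one/U) \to \one \otimes (\one/U)$. Hence
 \begin{equation}\label{E:idempotent}
  U \otimes (\one/U) = 0, \qquad U \otimes U \cong U.
 \end{equation}
 We claim that $U$ is a direct summand. By Zorn's lemma, there is a maximal $U' \subset \one$ with $U \cap U' = 0$. Suppose $W := U \oplus U'$ is a proper subobject. By (b), there exists $Y \in \calD$ with $c((\one/W) \otimes Y) \neq 0$. By (a), there is then a non-zero morphism $(\one/W) \otimes Y \to \one$. By Equation~\eqref{E:idempotent}, its image $J$ satisfies $W \otimes J = 0$, and
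 \[
  W \cap J \cong (W \cap J) \otimes (W \cap J) \subset W \otimes J = 0.
 \]
 So $U' \oplus J$ contradicts the maximality of $U'$, which proves the claim.

 The cocontinuous comonad $c \circ u$ on $\Vect$ makes $C := c(\one) = Z(S^2)$ into a coalgebra with dual algebra $\End(\one)$. This algebra is commutative, so $C$ is cocommutative. Since $\Bbbk$ is algebraically closed, $C$ is a direct sum of pointed irreducible coalgebras $C_i$ \cite[Section~8.0]{Sw69}. Hence $\End(\one) = \prod_i C_i^*$, where each $C_i^*$ is local with residue field $\Bbbk$.

 Let $p_i$ be the corresponding idempotents, and let $\one_i$ be their images. Each $\one_i$ is indecomposable, and thus simple, by the claim. So $C_i^* = \End(\one_i)$ is a field, and equals $\Bbbk$. The projection onto a complement of $\bigoplus_i \one_i \subset \one$ is annihilated by every $p_i$, so it vanishes. Therefore, $\one = \bigoplus_i \one_i$.

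 The left and right actions of $\End(\one)$ on objects of $\calD$ agree, thanks to the braiding. Let $\calD_i$ consist of the objects on which $p_i$ acts as the identity. Then $\calD \simeq \bigoplus_i \calD_i$, and $m$ maps $\calD_i \boxtimes \calD_i$ to $\calD_i$ and kills $\calD_i \boxtimes \calD_{i'}$ for $i \neq i'$. Its adjoint $\delta$ therefore maps $\calD_i$ to $\calD_i \boxtimes \calD_i$, and (a)--(d) restrict to each summand.
\end{proof}

\subsection{Finiteness and rigidity}

In the next two proofs, we work in a single summand and drop the index $i$ from the notation. Our treatment of projective objects follows the rigidity criterion used in \cite{BJS21}.

\begin{lemma}\label{L:ribbon}
 For every $i \in I$, there is a finite ribbon category $\calC_i$ such that $\calD_i \simeq \tilde{\calC}_i$ as a balanced algebra.
\end{lemma}

\begin{proof}
 The functor $V \mapsto V \otimes \Delta$ is $\delta \circ u$. It is right adjoint to $c \circ m$, so it preserves products. Suppose $\Delta$ is a directed union of subobjects $\Delta_k$. Then $m(\Delta)$ is the directed union of the subobjects $m(\Delta_k)$. Since $\one$ is simple, the unit $\one \to m(\Delta)$ of $\delta \dashv m$ factors through some $m(\Delta_k)$. By adjunction, $\id_\Delta$ factors through $\Delta_k$. So $\Delta$ is finitely generated, and Proposition~\ref{P:finite} gives $\calD \simeq \Mod_B$ with $B$ finite-dimensional.

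 Let $Q$ be a finitely generated projective module. The functor $Q \boxtimes \_ : \calD \to \calD \boxtimes \calD$ has right adjoint $\calD(Q,\_) \boxtimes \id$, as a right $\calD$-module functor. By (c), the functor $Q \otimes \_ = m \circ (Q \boxtimes \_)$ has a right adjoint among right module endofunctors of $\calD$. These form a monoidal category equivalent to $\calD$, so $Q$ is dualizable.

 Since $\otimes$ is exact, the cokernel of a morphism $f$ between dualizable objects is dualizable, with dual $\ker f^*$. Hence all finite-dimensional modules are dualizable. Conversely, the simple module $\one$ is compact, so every dualizable object is compact, that is, finite-dimensional. The finite-dimensional modules therefore form a rigid monoidal subcategory, and we let $\calC$ be its opposite. Applying (d) to $\ev_X$ gives $\theta_{X^*} = (\theta_X)^*$, so $\calC$ is ribbon.
\end{proof}

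\subsection{Factorizability and anomaly}

\begin{lemma}\label{L:modular}
 For every $i \in I$, the category $\calC_i$ is modular, and $\xi(\calC_i) = \zeta^2$.
\end{lemma}

\begin{proof}
 Composing $Z$ with the projection onto our summand gives a monoidal functor $\NCob(\varnothing,S^1) \to \calD^\op$. We keep the names $t$, $t'$, $e$, $\iota$, and $\omega$ for the images of the morphisms of Section~\ref{S:torus}. The object $\Delta$ is a finitely generated $B \otimes B$-module, so it belongs to $\calC \boxtimes \calC$. Hence the image $m(\Delta)$ of $T$ belongs to $\calC \subset \calD^\op$. From now on, all arrows are read in $\calC$ and in its box powers.

 By the adjunction $P \dashv P^\dagger$, the pair $(\Delta,e)$ represents the functor $\calC(m(\_),\one)$. For $X \in \calC$, let $j_X : X^* \boxtimes X \to \Delta$ be the morphism satisfying $e \circ m(j_X) = \ev_X$. Then $\iota = m(j_{\one})$. The morphism $j_{\one}$ is non-zero and has a simple source, so it is a monomorphism.

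 Let $X$ be transparent. The double braiding of the two middle factors is the identity at every object $X^* \boxtimes X \boxtimes Y \boxtimes Y'$. Since $\Delta$ embeds in a finite sum of objects $Y \boxtimes Y'$, it is also the identity at $X^* \boxtimes X \boxtimes \Delta$. By naturality,
 \[
  \omega \circ (m(j_X) \otimes \id) = \ev_X \otimes e.
 \]
 This holds in particular for $X = \one$. Since $\omega$ is non-degenerate, by Lemma~\ref{L:torus}(i), we deduce
 \[
  m(j_X) = m(j_{\one}) \circ \ev_X.
 \]
 The functor $m$ is exact and kills none of the simple objects $Y \boxtimes Y'$, so it is faithful. Therefore, the composition of $j_X$ with the cokernel of $j_{\one}$ vanishes. This means that $j_X = j_{\one} \circ \sum_{k=1}^n f_k \boxtimes g_k$ for some $f_k : X^* \to \one$ and $g_k : X \to \one$. Applying $m$ and composing with $e$, we get $\ev_X = \sum_k f_k \otimes g_k$. By the zig-zag identity, $\id_X$ factors through $\one^{\oplus n}$. So $X$ is a direct sum of copies of $\one$, and $\calC$ is modular.

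 The pair $(\Delta,e)$ is determined by $\calC$ up to unique isomorphism. The morphisms $t$, $\iota$, and $\omega$ are built from this pair and from the ribbon structure, and $t'$ is determined by $t$ and $\omega$. Hence the two scalars $e \circ t^{q \pm 1} \circ t' \circ \iota$ depend only on the ribbon category $\calC$, and not on the ETQFT in which it occurs. By Lemma~\ref{L:torus}(iii), they equal $\zeta^{n_\pm}$, so $\zeta^2$ depends only on $\calC$. Since $\calC$ is modular, it also occurs in the ETQFT $Z_{\calC,\lambda}$ of Proposition~\ref{P:existence}. Thus $\zeta^2 = \zeta_\lambda^2 = \xi(\calC)$.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem~\ref{T:A}]
 By Theorem~\ref{T:B} and Remark~\ref{R:fam}, the $2$-functors
 \[
  \ETQFT_\zeta(\PrL^\co) \to \Bal(\PrL^\co) \leftarrow \Fam_\zeta
 \]
 are equivalences on morphism groupoids. By Lemmas~\ref{L:unit}--\ref{L:modular}, the essential image of the first is contained in that of the second. Conversely, given $(\calC_i)_{i \in I} \in \Fam_\zeta$, let $\lambda_i$ be the normalized integral form with $\zeta_{\lambda_i} = \zeta$. By Propositions~\ref{P:existence} and \ref{P:sum}, the direct sum of the theories $Z_{\calC_i,\lambda_i}$ realizes the family. This proves the second equivalence.

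 In the same way, $\ETQFT_\zeta(\FCat) \to \Bal(\PrL^\co)$ is an equivalence on morphism groupoids. For an object of its image, the unit $\bigoplus_i \one_i$ is compact, so $I$ is finite. All finite families are realized, by the last assertion of Proposition~\ref{P:sum}. This proves the first equivalence.
\end{proof}

\begin{corollary}\label{C:simple}
 Let $Z$ be an ETQFT with target $\FCat$ or $\PrL^\co$ such that $\dim Z(S^2) = 1$. Then $Z \simeq Z_{\calC,\lambda}$ for a pair $(\calC,\lambda)$ that is unique up to ribbon equivalence, and the automorphism $2$-group of $Z$ is equivalent to the $2$-group of ribbon autoequivalences of $\calC$. In particular, up to equivalence, $Z$ takes values in $\FCat$, and it extends to a symmetric monoidal $2$-functor on $\ACob_\calC$ containing both the Kerler--Lyubashenko TQFT and its renormalized version.
\end{corollary}

\begin{proof}
 By Lemma~\ref{L:unit}, the family attached to $Z$ has a single member, and the anomaly determines $\lambda$. The statement follows from Theorem~\ref{T:A} and from the main theorem of \cite{D26}.
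\end{proof}

\begin{remark}
 The $2$-category $\mathbf{Bimod}_\Bbbk$ of small linear categories and bimodules, which also appears in the question of \cite[Section~1.3]{L25}, is equivalent to the full sub-$2$-category of $\PrL$ formed by presheaf categories. Every $\bigoplus_i \tilde{\calC}_i$ is a presheaf category. Hence $\ETQFT_\zeta(\mathbf{Bimod}_\Bbbk^\co) \simeq \Fam_\zeta$ as well. The reversal of $2$-morphisms accounts for the convention of \cite{L25}, where components are required to meet the incoming boundary.
\end{remark}

\appendix

\section{Finiteness criterion}\label{A:finite}

In this appendix, we prove Proposition~\ref{P:finite}. The first assertion of part (i) is due to Stefanich \cite{St23}. We give a proof because we need the adjunction it produces. The retract argument goes back to the theory of continuous categories \cite{JJ82}, and the use of idempotent ideals to Roos \cite{R65}.

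\begin{lemma}\label{L:limits}
 Let $\calD \in \PrL$ be dualizable, and let $\calP$ be the category of linear presheaves on a small full subcategory $\calD_0 \subset \calD$. If the restricted Yoneda functor $N : \calD \to \calP$ is fully faithful, then its left adjoint $L$ preserves limits.
\end{lemma}

\begin{proof}
 By duality, the functor $L \circ \_ : \PrL(\calD,\calP) \to \PrL(\calD,\calD)$ is identified with $L \boxtimes \id_{\calD^\vee}$. It has a fully faithful right adjoint, so it is essentially surjective. Choose a cocontinuous $K : \calD \to \calP$ with an isomorphism $\kappa : LK \cong \id$.

 The representable presheaves are the objects $NX$ with $X \in \calD_0$. On these, the composite $LKLNX \cong LNX \cong X$ is adjoint to a natural morphism $KLNX \to NX$. Since $KL$ is cocontinuous, this extends to a natural transformation $\rho : KL \Rightarrow \id_\calP$. We have $L\rho = \kappa L$ on representables, and hence everywhere. For $X \in \calD$ and $F \in \calP$, the composite
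 \[
  \calD(X,LF) \to \calP(KX,F) \to \calD(X,LF)
 \]
 of $f \mapsto \rho_F \circ Kf$ and $g \mapsto Lg \circ \kappa_X^{-1}$ is therefore the identity. So $\calD(X,L\_)$ is a retract of a functor preserving limits, for every $X$. It follows that $L$ preserves limits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:finite}]
 (i) Applying Lemma~\ref{L:limits} to a small dense subcategory shows that $\calD$ is an exact localization of a presheaf category, and hence a Grothendieck category. Let $R$ be the endomorphism algebra of a generator. By the Gabriel--Popescu theorem, the lemma also applies to $N : \calD \to \Mod_R$. Its left adjoint $L$ thus preserves limits and colimits, and so has a left adjoint $S$. Since $N$ is fully faithful, so is $S$, and $LS \cong \id$. The functor $L \boxtimes L$ has left adjoint $S \boxtimes S$, so
 \[
  X \boxtimes Y \cong (L \boxtimes L)(NX \otimes NY)
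 \]
 is left exact in each variable. It is right exact by definition.

 (ii) We identify $\calD \boxtimes \calD^\vee$ with $\PrL(\calD,\calD)$, so that $\Delta$ becomes $\id_\calD$. This category is dualizable, and hence Grothendieck. We also identify $R$-bimodules with cocontinuous endofunctors of $\Mod_R$. The functor
 \[
  \Phi : \PrL(\Mod_R,\Mod_R) \to \PrL(\calD,\calD), \qquad F \mapsto LFS,
 \]
 preserves colimits. It preserves limits too, having left adjoint $G \mapsto SGL$, and it sends $R$ to $\Delta$.

 Let $\tilde{\fm}$ be the bimodule corresponding to $SL$, and let $\fm \subset R$ be the image of the counit $\tilde{\fm} \to R$. The counit becomes invertible after applying $L$. This has the following consequences.
 \begin{itemize}
  \item[(1)] We have $\tilde{\fm} \otimes_R \tilde{\fm} \cong \tilde{\fm}$, so $\fm^2 = \fm$. Also, $\Phi(\fm) = \Phi(R)$.
  \item[(2)] A module $M$ satisfies $LM = 0$ if and only if $M\fm = 0$, because $M\fm$ is the image of the counit $SLM \to M$.
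 \end{itemize}
 Moreover, $S\Phi(F)L$ corresponds to $\tilde{\fm} \otimes_R F \otimes_R \tilde{\fm}$, which surjects onto $\fm F \fm$. Hence:
 \begin{itemize}
  \item[(3)] If $\Phi(F) = 0$, then $\fm F \fm = 0$.
 \end{itemize}

 The ideal $\fm$ is the directed union of the finitely generated two-sided ideals it contains. Since $\Delta = \Phi(\fm)$ is finitely generated, one of these ideals $\mathfrak{a}$ satisfies $\Phi(R/\mathfrak{a}) = 0$. By (1) and (3), we have $\fm = \fm R \fm \subset \mathfrak{a}$. So $\fm$ is a finitely generated two-sided ideal.

 Next, let $F$ be the cokernel of the bimodule map $\Bbbk^R \otimes R \to R^R$, where both products are indexed by the set $R$. By hypothesis, $\Phi$ sends this map to an isomorphism, so $\fm F \fm = 0$. Thus, for $x,y \in \fm$, the family $(xzy)_{z \in R}$ lies in the image of $\Bbbk^R \otimes R$. This means that
 \begin{equation}\label{E:finite}
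  \dim xRy < \infty \quad \text{for all } x,y \in \fm.
 \end{equation}

 Let $\fe \subset \fm$ be the ideal generated by the idempotents of $\fm$. By Equation~\eqref{E:finite}, every $x \in \fm$ is algebraic over $\Bbbk$, so $x^n = x^n p$ for some $n \geqslant 1$ and some idempotent $p \in x\Bbbk[x]$. Hence $\fm/\fe$ is a nil ideal of $\bar{R} := R/\fe$. For $x \in \fm$, the right ideal $x\bar{R}$ acts by left multiplication on the finite-dimensional space $x\bar{R}x$, as an algebra of nilpotent operators. Such an algebra is nilpotent. So $(x\bar{R})^n x\bar{R}x = 0$ for some $n$, and the ideal $\bar{R}x\bar{R}$ is nilpotent. Being a finite sum of such ideals, $\fm/\fe$ is nilpotent. It is also idempotent, so $\fm = \fe$.

 It follows that $\fm$ is generated by finitely many idempotents $p_1,\ldots,p_n$. Let $Q := \bigoplus_k p_kR$. The algebra $B := \End_R(Q) = \bigoplus_{h,k} p_hRp_k$ is finite-dimensional, by Equation~\eqref{E:finite}. Both $L : \Mod_R \to \calD$ and $\Hom_R(Q,\_) : \Mod_R \to \Mod_B$ are exact and have fully faithful right adjoints. By (2), they have the same kernel. Therefore, $\calD$ and $\Mod_B$ are equivalent to the same Serre quotient of $\Mod_R$.
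\end{proof}

\end{document}
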